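# Inflation, graceful exit and reheating from the semiclassical Einstein equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the future of flat cosmological solutions of the semiclassical Einstein equation with vanishing cosmological constant, driven by a conformally coupled scalar field of mass $m>0$. The fourth-order term of the equation is kept, and its mass scale $M$, the scalaron mass, is assumed to exceed $2m$. We prove that every initially expanding solution whose scales are sufficiently far below the Planck scale is future complete. It may inflate for many e-folds, but inflation ends, the energy of the curvature oscillations passes to the quantum field, and the scale factor grows like $t^{2/3}$. For $\mathrm GM^2\to0$ we derive the Boltzmann equations of reheating, including the decay rate and the particle spectrum, with an error that is uniform up to infinite time. The full backreaction is retained and no cutoff is imposed. This proves the scenario proposed by Starobinsky in 1980 for this field.

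## Introduction

An existence theorem for the semiclassical Einstein equation becomes a statement about cosmology only when one also knows what its solutions do. The best-known prediction is due to Starobinsky [19]. The fourth-order terms in the quantum stress-energy tensor drive a phase of inflation, after which the curvature oscillates with a frequency $M$. These oscillations, the *scalaron*, create particles, die out, and leave behind an ordinary Friedmann universe.

The last stage, called *reheating*, was worked out by Vilenkin [22], Mijić, Morris and Suen [13], and Suen and Anderson [21]. See [2] for numerical solutions and [3, 5] for more recent treatments of the backreaction. The analytic arguments expand the state perturbatively and treat the curvature as a nearly harmonic oscillation, without control of the errors. Since the damping is slow, these errors act for a very long time.

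The mathematical theory started with the second-order equation obtained by renormalizing the fourth-order terms away. Dappiaggi, Fredenhagen and Pinamonti [4] analysed it for massless fields, and approximately for massive ones. Pinamonti [15] constructed local solutions. Pinamonti and Siemssen [16], [17, Chap. 8] obtained maximal solutions, without deciding whether these end in a singularity. The fourth-order equation, left open in [17], was solved for short times by Gottschalk and Siemssen [9] and by Meda, Pinamonti and Siemssen [12]. Its long-time behaviour has been studied after linearization [7], and in situations where it reduces to an ordinary differential equation [1, 8]. In classical $R+R^2$ gravity without matter the scalaron dominates forever, so the following question concerns the nonlocal part of the equation:

*Do the exact solutions of the semiclassical Einstein equation leave inflation, reheat and approach a classical Friedmann universe, and do the customary rate equations describe this process?*

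We answer both parts affirmatively for the field studied in [16, 17].

- Theorem 3.3 gives completeness, inflation and the exit from inflation. The data may be large on the scale $M$.
- Theorem 5.2 shows that all these solutions reheat and approach the Einstein–de Sitter expansion.
- Theorem 6.2 derives the rate equations, with the decay rate known from perturbation theory,
$$\Gamma=\frac{\mathrm Gm^4}{6M}\sqrt{1-\frac{4m^2}{M^2}} .$$

The proof starts by writing the equation as a Friedmann equation for an averaged Hubble function $h$, in which the scalaron and the particles both have non-negative energy. This yields $h\asymp 1/t$. We then separate the modes at the physical momentum $t^{-3/8}$. The slow ones are controlled by their energy, while the fast ones dephase and act on the scalaron as a friction. The friction is an instance of radiation damping by Fermi's golden rule, in the spirit of Soffer and Weinstein [18].

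## 1 Preliminaries

### 1.1 Homogeneous and isotropic states

Consider the metric $-\mathrm dt^2+a(t)^2\mathrm d\vec x^{\,2}$ with $a(0)=1$ and $H=\dot a/a$, and a field with $(-\nabla^a\nabla_a+\frac16R+m^2)\varphi=0$. Primes on functions of time denote derivatives in conformal time. For a comoving momentum $k$ we put
$$p=\frac ka,\qquad E=E(p)=\sqrt{p^2+m^2},\qquad \Omega=aE,\qquad \gamma=\frac{\dot\Omega}{\Omega}=\frac{m^2H}{E^2},\qquad \theta=\int_0^tE\,\mathrm dt' .$$

We describe a homogeneous and isotropic state $\omega$ by variables $n_k(t)\in\mathbb R$ and $s_k(t)\in\mathbb C$ of the type introduced in [23]. With $\phi=a\varphi$, the symmetrized equal-time correlations of $(\phi,\phi)$, $(\phi',\phi')$ and $(\phi,\phi')$ have the spatial Fourier transforms
$$\Omega^{-1}(n+\tfrac12+\operatorname{Re}s),\qquad \Omega(n+\tfrac12-\operatorname{Re}s),\qquad \operatorname{Im}s .$$
Positivity of the state means $n\ge0$ and $|s|^2\le n(n+1)$. In particular, $|s|\le n+\sqrt n$. The field equation becomes
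$$\dot n=\gamma\operatorname{Re}s,\qquad \dot s=-2\mathrm iEs+\gamma(n+\tfrac12). \tag{1.1}$$

Let $\mathrm d\mu=p^2\mathrm dp/(2\pi^2)$. For a real function $f(p)$ we write
$$N[f]=\int f\,n\,\mathrm d\mu,\qquad S[f]=\int f\,s\,\mathrm d\mu,$$
where $n$ and $s$ are evaluated at $k=a(t)p$. We abbreviate
$$\varrho=N[E],\qquad P=N\big[p^2/(3E)\big],\qquad \Phi=N[E^{-1}]+\operatorname{Re}S[E^{-1}].$$

### 1.2 The semiclassical Friedmann equations

For conformal coupling, the adiabatic subtraction of order zero makes the energy density and the Wick square finite. It agrees with Hadamard point-splitting up to local terms [14], [10], [17, Sects. 7.3, 8.1]. In our variables the renormalized energy density and trace are
$$\begin{aligned}
\omega({:}\rho{:})&=\varrho+\kappa H^4+c_1m^4+c_2m^2H^2+c_3(2H\ddot H-\dot H^2+6H^2\dot H),\\
-\omega({:}T{:})&=m^2\Phi+4\kappa H^2(\dot H+H^2)+4c_1m^4+\tfrac13c_2m^2R+\tfrac13c_3(\ddot R+3H\dot R).
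\end{aligned}$$
Here $R=6\dot H+12H^2$, the constant $\kappa=1/(960\pi^2)$ comes from the trace anomaly, and the $c_i$ are renormalization constants.

We set the total cosmological constant to zero, so that the Minkowski vacuum is a solution, and absorb $c_2$ into Newton's constant $\mathrm G$. Starobinsky's model is the choice $8\pi\mathrm Gc_3/3=-M^{-2}<0$. We use units with $M=1$ and assume throughout that $0<m<\frac12$. Put
$$\varepsilon=\frac{8\pi\mathrm G}3,\qquad p_*=\sqrt{\tfrac14-m^2},\qquad \Gamma=\frac{\varepsilon m^4p_*}{8\pi}.$$
Thus $\varepsilon$ measures $M^2$ in Planck units, and $E(p_*)=\frac12$.

Introduce
$$v=\dot H,\qquad h=\ddot H+3H\dot H+H,\qquad x=H-h,\qquad Z=x+\mathrm iv .$$
The first Friedmann equation reads $2Hh=H^2+v^2+\varepsilon\varrho+\varepsilon\kappa H^4$, that is,
$$h^2=|Z|^2+\varepsilon\varrho+\varepsilon\kappa H^4. \tag{1.2}$$
We call $|Z|^2/\varepsilon$ the energy density of the scalaron. Given (1.2), the traced equation is equivalent to
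$$\dot H=v,\qquad \dot v=-x-3Hv,\qquad \dot h=-3v^2-2\varepsilon\varrho+\tfrac12\varepsilon m^2\Phi+2\varepsilon\kappa H^2v. \tag{1.3}$$
By (1.1) we have $\dot\varrho=-4H\varrho+m^2H\Phi$. It follows by differentiation that (1.1) and (1.3) preserve (1.2). The system (1.1)–(1.3) is the semiclassical Einstein equation.

### 1.3 Initial data

**Definition 1.1.** Data $(H_0,v_0,h_0,n_0,s_0)$ at $t=0$ are *admissible* if $H_0>0$, the state is positive, (1.2) holds, and the quantities
$$W=\int\frac{\sqrt{n_0}}E\,\mathrm d\mu,\qquad 
\|\omega\|=W+\int E^2n_0\,\mathrm d\mu+\inf_{\zeta\in\mathbb C}\Big(|\zeta|+\int E^{1/2}\big|s_0-\zeta E^{-3}\big|\,\mathrm d\mu\Big)$$
are finite. They are *sub-Planckian* if, in addition,
$$\varepsilon\,(1+h_0^2+W)\le\varepsilon_0 . \tag{1.4}$$

The number $\varepsilon_0\in(0,1]$ depends only on $m$ and is fixed in Sects. 3 and 5. Condition (1.4) says that $M^2$, $h_0^2$ and $W$ are small compared with the squared Planck mass. The state used in [16, 17] is $n_0=s_0=0$. Hadamard states are discussed in Proposition 2.2.

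Constants written $C_0$, and those implied by $O_0(\cdot)$, depend only on $m$. Those implied by $\lesssim$, $\asymp$ and $O(\cdot)$ may also depend on a number
$$Q\ge h_0+h_0^{-1}+\|\omega\| .$$
Unless stated otherwise, they do not depend on $\varepsilon$.

## 2 Local solutions

Let $\dot\alpha=\frac12\gamma\mathrm e^{2\mathrm i\theta}\beta$ and $\dot\beta=\frac12\gamma\mathrm e^{-2\mathrm i\theta}\alpha$, with $\alpha(0)=1$ and $\beta(0)=0$. Then $|\alpha|^2-|\beta|^2=1$, and (1.1) is solved by
$$\begin{aligned}
n&=|\alpha|^2n_0+|\beta|^2(n_0+1)+2\operatorname{Re}(\alpha\beta s_0),\\
s&=\mathrm e^{-2\mathrm i\theta}\big(\alpha^2s_0+\bar\beta^2\bar s_0+(2n_0+1)\alpha\bar\beta\big).
\end{aligned}\tag{2.1}$$
In particular,
$$\sqrt n\le(|\alpha|+|\beta|)\sqrt{n_0}+|\beta|. \tag{2.2}$$
With
$$b=\frac{\gamma}{4E}=\frac{m^2H}{4E^3},\qquad \dot b=\frac{m^2}4\Big(\frac v{E^3}+\frac{3H^2p^2}{E^5}\Big),$$
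an integration by parts gives
$$\beta(t)=\mathrm i\big[b\alpha\mathrm e^{-2\mathrm i\theta}\big]_0^t-\mathrm i\int_0^t(\dot b\alpha+b\dot\alpha)\mathrm e^{-2\mathrm i\theta}\,\mathrm dt'. \tag{2.3}$$

The next statement adapts the fixed-point argument of [16] to our class of states.

**Proposition 2.1.** *Admissible data determine a unique maximal solution of (1.1)–(1.3) with $a\in C^4$. It satisfies*
$$h>0,\qquad 0\le H\le2h,\qquad |Z|\le h,\qquad \varepsilon\varrho\le h^2. \tag{2.4}$$
*It extends beyond every finite time up to which $h$ stays bounded.*

*Proof.* Work on a compact interval of conformal time. Let $a$ range over a bounded subset of $C^2$ on which $1/a$ is also bounded. The constants in this proof depend on that set.

Gronwall's inequality bounds $\alpha$ and $\beta$. It also shows that their variations, like that of $\theta$, are $O(\|\delta a\|_{C^2})$ uniformly in $k$. Since $b$ and $b'$ are $O(E(k)^{-3})$, (2.3) improves this to
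$$|\beta|\le CE(k)^{-3},\qquad |\delta\beta|\le CE(k)^{-3}\|\delta a\|_{C^2}.$$
Now $\int(En_0+|s_0|/E)\,\mathrm d\mu$ is finite. Hence, by (2.1), $\varrho$ and $\Phi$ are causal Lipschitz maps from the given subset of $C^2$ to $C^0$.

A continuous $v$ determines $a\in C^2$ through $a'=a^2H$ and $H'=av$. The integrated equations for $(v,h)$ are therefore a contraction in $C^0$ on short intervals. The same argument applies to extensions of a given solution, and backwards in time.

If $h$ vanished at some time, (1.2) would give $H=v=0$ and $n=s=0$ there. By uniqueness the solution would be the Minkowski vacuum, contradicting $H_0>0$. As $h_0>0$, we get $h>0$, and the rest of (2.4) follows from (1.2).

Finally, a bound for $h$ up to a finite time bounds $H$, $v$, $a$, $1/a$, and hence the right-hand sides of (1.3). So the solution has a limit and can be continued. ∎

By (2.2), on compact time intervals $E^2n+|s|/E$ is dominated by a fixed integrable function of $k$. This justifies all differentiations under the integral below.

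**Proposition 2.2.** *Let $H_1>0$, $v_1\in\mathbb R$ and $\delta>0$. There is a $Q$ such that, for every $\varepsilon\le1$, there are admissible data bounded by $Q$, with $|H_0-H_1|+|v_0-v_1|<\delta$, whose solution has a smooth metric and a Hadamard state.*

*Proof.* **Regularity.** Suppose that $a$ is constant at early times and that $n=s=0$ there. We claim that $a\in C^{l+2}$ implies that the conformal time derivatives of $n$ and $s$ up to order $l$ are $O(E(k)^{-3})$, locally uniformly in time.

For $l=0$ this was shown above, even with $n=O(E(k)^{-6})$. Assume it for $l-1$ and put $\hat\gamma=\Omega'/\Omega$. The first equation in (1.1) bounds $n^{(l)}$. The second, differentiated $l$ times, shows that $z=s^{(l)}+\mathrm i\hat\gamma^{(l)}/(4\Omega)$ satisfies $z'=-2\mathrm i\Omega z+O(E(k)^{-3})$. The claim follows.

Consequently $\Phi,\varrho\in C^l$. The case $l=1$ and (1.1) also give $s=-\mathrm ib+O(E(k)^{-4})$, so that $\|\omega\|$ is finite at every time.

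**Construction.** We use a tow-in argument, as in [9]. On a short interval $[0,t_1]$ solve $\dot v=h-H-3Hv$ with initial values $(H_1,v_1)$ and
$$h=\frac{H^2+v^2+\varepsilon\kappa H^4+\varepsilon\vartheta\varrho}{2H}.$$
Here $\vartheta(t)\in[0,1]$ is smooth, vanishes near $0$ and equals $1$ near $t_1$. To define $\varrho$, continue $H$ smoothly to the past so that it vanishes for $t\le-1$, and start there from the Minkowski vacuum.

The contraction argument gives a solution, with $t_1$ and the $C^3$ norm of $a$ controlled independently of $\varepsilon$ and $\vartheta$. For small $t_1$, the pair $(H,v)$ stays $\delta$-close to $(H_1,v_1)$ and $H$ stays positive. Near $t_1$ equation (1.2) holds, and its derivative gives (1.3). Take $t_1$ as the new origin of time, normalize $a$, and continue by Proposition 2.1.

In both regions $a\in C^{l+2}$ implies $a\in C^{l+3}$, so $a$ is smooth. The state is Hadamard in the past, and therefore everywhere [6]. ∎

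Any other homogeneous and isotropic Hadamard state in mode form differs from a state of this kind by functions of $k$ with finite moments of all orders [17, Sect. 6.2.2]. So $\|\omega\|$ is finite for all such states.

## 3 Global solutions

**Lemma 3.1.** *If $h\le\bar h$ on $[0,t]$, where $\bar h\ge2$, then at time $t$*
$$\int\frac{\sqrt n}{E}\,\mathrm d\mu\le W+C_0\log\big((1+t)\bar h\big),\qquad \varrho\le2\varrho(0)+C_0\log\big((1+t)\bar h\big).$$

*Proof.* Since $\gamma\ge0$, we have $|\alpha|+|\beta|\le(\Omega/\Omega(0))^{1/2}\le(E/p)^{1/2}$. Moreover $a\ge1$ and $\Omega(0)\le\Omega\le a\Omega(0)$. Therefore the first term in (2.2) contributes at most $W$ and $2\varrho(0)$, respectively.

As $|\alpha|\ge1$, we also get $|\beta|\le(E/p)^{1/2}-1$. This is at most $C_0p^{-1/2}$ for $p\le1$ and at most $C_0p^{-2}$ for $p\ge1$. The physical momentum of a mode does not increase, so (2.3) gives $|\beta|\le C_0(1+t)\bar h^2p^{-3}$ for $p\ge1$. Integrating the smaller of these bounds produces the logarithms. ∎

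**Lemma 3.2.** *There is a function $U(t)$ such that, whenever $h\le1$,*
$$U=h\,(1+O_0(\eta)),\qquad \dot U=-\tfrac32(h^2+\varepsilon P)+O_0(\eta h^2),\qquad \eta=h+\sqrt\varepsilon .$$

*Proof.* Put $u=h-\frac23\varepsilon\kappa H^3+\frac14\varepsilon m^2\operatorname{Im}S[E^{-2}]$. We have $\operatorname{Im}\dot s=-2E\operatorname{Re}s$ and $2\varrho-\frac12m^2N[E^{-1}]=\frac32(\varrho+P)$. Hence
$$\dot u=-3v^2-\tfrac32\varepsilon(\varrho+P)-\tfrac14\varepsilon m^2H\operatorname{Im}S[3E^{-2}-2p^2E^{-4}].$$
The Cauchy–Schwarz inequality and (2.4) give
$$\varepsilon\int E^{-2}|s|\,\mathrm d\mu\le C_0\varepsilon(\varrho+\sqrt\varrho)\le C_0\eta h .$$
So $u=h+O_0(\eta h)$, and the last term of $\dot u$ is $O_0(\eta h^2)$. Furthermore,
$$\frac{\mathrm d}{\mathrm dt}\big((H-u)v\big)=(v-\dot u)v-(H-u)(x+3Hv)=v^2-x^2+O_0(\eta h^2).$$
By (1.2), $U=u+\frac32(H-u)v$ has the stated properties. ∎

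Note that $0\le\varepsilon P\le h^2/3$. We can therefore fix $h_*\le\frac13$ and restrict $\varepsilon_0$, both in terms of $m$, so that
$$\Big|\frac Uh-1\Big|\le10^{-5},\qquad \frac32-10^{-4}\le\frac{\mathrm d}{\mathrm dt}\frac1U\le2+10^{-4}\qquad\text{whenever }h\le3h_*. \tag{3.1}$$

**Theorem 3.3.** *If $\varepsilon_0$ is small enough, every solution with sub-Planckian data has the following properties.*

*(a) It exists for all $t\ge0$, and its future-directed causal geodesics are complete.*

*(b) (Inflation) If $v_0\ge-\frac16$ and $H_0^2>\frac16$, then $\ddot a>0$ on an initial interval during which $\log a$ grows by at least $3H_0^2-\frac12$.*

*(c) (Exit) There is a $T_0\le C_0(1+h_0)$ such that $0\le H\le C_0/(1+t-T_0)$ for $t\ge T_0$.*

*Proof.* Let $[0,T_0)$ be the maximal interval on which the solution exists and $h_*<h<4(1+h_0)$. If $h_0\le h_*$, put $T_0=0$. On this interval $\varepsilon\kappa H^2\le\frac14$ by (1.4).

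**A Lyapunov function.** Put
$$\Delta=v^2+\varepsilon\varrho,\qquad Y=\frac{H^2}{1+H^2},\qquad V=\int\frac{\sqrt n}E\,\mathrm d\mu .$$
Since $m^2\Phi\le2\varrho+V$, equation (1.3) gives
$$\frac{\mathrm d}{\mathrm dt}\big(h-\tfrac23\varepsilon\kappa H^3\big)\le-\Delta+\varepsilon V.$$
By (1.2), $-2Hx=\Delta-H^2+\varepsilon\kappa H^4$. Using $3|v|\le\frac18+18v^2$, we find
$$\frac{\mathrm d}{\mathrm dt}\frac{Hv}{1+H^2}\le v^2+\tfrac12\Delta+Y\big(3|v|-\tfrac38\big)\le20\Delta-\tfrac14Y .$$
Hence $L=h-\frac23\varepsilon\kappa H^3+\frac1{40}Hv/(1+H^2)$ satisfies
$$\tfrac12h\le L\le\tfrac{81}{80}h,\qquad \dot L\le-\tfrac1{160}(\Delta+Y)+\varepsilon V .$$

**A lower bound for the dissipation.** Suppose that $\int_I(\Delta+Y)\,\mathrm dt\le d\le\frac12$ on a unit interval $I\subset[0,T_0)$. Then $H^2\le2d$ somewhere in $I$, and $\int_Iv^2\,\mathrm dt\le d$. So $H\le3\sqrt d$ on $I$.

Test the identity $h=\ddot H+\frac32\frac{\mathrm d}{\mathrm dt}H^2+H$ against a fixed non-negative bump function supported in $I$. This gives $h_*\le C_0\sqrt d$. Thus $\int_I(\Delta+Y)\,\mathrm dt\ge d_*$ for every such $I$, where $d_*\in(0,\frac12]$ depends only on $m$.

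**Conclusion.** Put $T_*=2+324h_0/d_*$. For $t<\min\{T_0,T_*\}$, Lemma 3.1 gives $\varepsilon V\le C_0\varepsilon(1+h_0^2+W)$. This is at most $d_*/320$ if $\varepsilon_0$ is small. Then
$$\tfrac12h(t)\le L(t)\le\tfrac{81}{80}h_0+\frac{d_*}{320}(2-t).$$
The right-hand side vanishes at $T_*$, so $T_0<T_*$. It also keeps $h$ away from $4(1+h_0)$. By Proposition 2.1 the solution extends beyond $T_0$, and $h(T_0)=\min\{h_0,h_*\}$.

From then on $U$ decreases by (3.1), and $h\le2h_*$. This proves global existence and (c). Completeness follows from $a\ge1$.

For (b), the bound $h\ge H/2$ gives $\dot v\ge-3H(v+\frac16)$. Hence $v\ge-\frac16$ and $H\ge H_0-t/6$ at all times. So $\ddot a/a=H^2+v>0$ for $t<6H_0-\sqrt6$, and integrating the lower bound for $H$ proves the claim. ∎

From now on the data are sub-Planckian.

**Corollary 3.4.** *We have $h\asymp(1+t)^{-1}$ and $\varrho\lesssim\log(2+t)$. There is a $T_1$ with $3\le T_1\lesssim1$ such that $0.499\le th\le0.667$ for $t\ge T_1$. For $t'\le t$,*
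$$\log\frac{a(t)}{a(t')}=\int_{t'}^th\,\mathrm dt''-\big[v+\tfrac32H^2\big]_{t'}^t,\qquad \frac{a(t')}{a(t)}\lesssim\Big(\frac{1+t'}{1+t}\Big)^{0.499}. \tag{3.2}$$
*Moreover $a^3h^2\lesssim1$ for $t\le\varepsilon^{-2}$, and $a^3h^2\asymp1$ for $t\le\varepsilon^{-1/4}$.*

*Proof.* The statements up to (3.2) follow from the preceding proof, (3.1), Lemma 3.1 and the definition of $h$. In particular $a\asymp\exp\int_0^th$. For $t\ge T_0$, Lemma 3.2 gives
$$\frac{\mathrm d}{\mathrm dt}\log\big(U^2\mathrm e^{3\int_0^t h}\big)=-\frac{3\varepsilon P}h+O(h^2+\sqrt\varepsilon h).$$
The error term has a bounded integral up to $\varepsilon^{-2}$. Finally, $0\le\varepsilon P/h\lesssim\varepsilon(1+t)\log(2+t)$, and this has a bounded integral up to $\varepsilon^{-1/4}$. ∎

## 4 The response of the quantum field

### 4.1 Adiabatic variables

Put $\tilde s=s+\mathrm ib$ and $\tilde n=n-b^2+2b\operatorname{Im}\tilde s$, and define $\tilde S[f]$ and $\tilde N[f]$ accordingly. Then $\operatorname{Re}\tilde S=\operatorname{Re}S$, and (1.1) becomes
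$$\dot{\tilde s}=-2\mathrm iE\tilde s+\mathrm i\dot b+\gamma n,\qquad \dot{\tilde n}=2\dot b\operatorname{Im}\tilde s. \tag{4.1}$$
Let $|\psi|\lesssim E^2$. By definition,
$$N[\psi]=\tilde N[\psi]+\frac{m^4H^2}{16}\int\psi E^{-6}\,\mathrm d\mu-\frac{m^2H}2\operatorname{Im}\tilde S[\psi E^{-3}]. \tag{4.2}$$
For a fixed time $t_1$, the function $\psi_t(p)=\psi\big(pa(t)/a(t_1)\big)$ is constant along each mode. Therefore
$$\frac{\mathrm d}{\mathrm dt}\big(a^3\tilde N[\psi_t]\big)=\frac{m^2}2a^3\Big(v\operatorname{Im}\tilde S[\psi_tE^{-3}]+3H^2\operatorname{Im}\tilde S[\psi_tp^2E^{-5}]\Big). \tag{4.3}$$

We measure test functions by
$$\|f\|=\max_{0\le j\le4}\ \sup_{p>0}E\,|D^jf|,\qquad D=p\,\partial_p .$$
For $t'\le t$ put $\lambda=a(t')/a(t)\le1$ and $\Theta(p)=\int_{t'}^tE\big(pa(t)/a(t'')\big)\,\mathrm dt''$. With $w_1=E^{-3}$ and $w_2=p^2E^{-5}$, define
$$K^j_f(t,t')=\int f(p)\,w_j(p/\lambda)\,\mathrm e^{-2\mathrm i\Theta(p)}\,\mathrm d\mu,\qquad j=1,2 .$$
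Duhamel's formula for (4.1) reads
$$\tilde S[f]=\int f\,\tilde s(0)\,\mathrm e^{-2\mathrm i\theta}\,\mathrm d\mu+\frac{\mathrm im^2}4\int_0^t\big(v(t')K^1_f+3H(t')^2K_f^2\big)\,\mathrm dt'+B[f], \tag{4.4}$$
where
$$B[f]=\int f\,\mathrm e^{-2\mathrm i\theta(t)}\int_0^t\big(\gamma n\,\mathrm e^{2\mathrm i\theta}\big)(t')\,\mathrm dt'\,\mathrm d\mu$$
describes processes stimulated by the particles already present. The principal part of (4.4) will be
$$J[f]=\frac{\mathrm im^2}4\int_{t/2}^tv(t')K_f^1(t,t')\,\mathrm dt' .$$

Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\chi_t(p)=\chi(t^{3/8}p)$. Then $\|\chi_tf\|\le C_0\|f\|$.

### 4.2 Dephasing

**Lemma 4.1.** *Let $\|f\|\le1$. Then $|K_f^j(t,t')|\le C_0(1+t-t')^{-3/2}$. If $t\ge1$ and $t'\le t/2$, then $|K^j_{\chi_tf}(t,t')|\le C_0t^{-17/8}$.*

*Proof.* The function $DE=p^2/E$ is increasing, and $|D^lE|\le C_0DE$ for $1\le l\le5$. As $a$ is non-decreasing, it follows that
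$$D\Theta\ge(t-t')\,p^2/E,\qquad |D^l\Theta|\le C_0D\Theta .$$
The amplitude $f(p)w_j(p/\lambda)$ and its first four $D$-derivatives are $O_0(E^{-4})$.

Take a smooth dyadic partition of unity in $p$ and integrate by parts four times in the variable $\log p$. The shell of radius $r$ contributes at most
$$C_0\,r^3E(r)^{-4}\min\Big\{1,\ \big((t-t')r^2/E(r)\big)^{-4}\Big\}.$$
Summing over all dyadic $r$ gives the first bound. Summing over the shells that meet $\{p\ge t^{-3/8}\}$ gives $C_0t^{15/8-4}$, which is the second. ∎

**Lemma 4.2.** *For $\|f\|\le1$ and $t\ge T_1$,*
$$\big|\tilde S[f]-J[f]-B[f]\big|\lesssim t^{-1.49}, \tag{4.5}$$
$$\varepsilon\big|\tilde S[f]-J[\chi_tf]-B[\chi_tf]\big|\lesssim t^{-2}+\sqrt\varepsilon\,t^{-1.55}, \tag{4.6}$$
$$\varepsilon\big|B[\chi_tf]\big|\lesssim\min\Big\{t^{-1.55},\ a(t)^{-3}\int_0^t\varepsilon a^3\varrho H\,\mathrm dt'\Big\}. \tag{4.7}$$

*Proof.* We apply (4.4) to $f$ and to $\chi_tf$. By (3.2), $a\gtrsim t^{0.499}$.

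**The initial state.** By admissibility $\tilde s(0)=\tilde\zeta E(k)^{-3}+r(k)$, with $|\tilde\zeta|+\int E^{1/2}|r|\,\mathrm d\mu\lesssim1$. The first summand contributes $\tilde\zeta K^1(t,0)$, which is covered by Lemma 4.1.

For $f$, the second summand contributes $O(a^{-3})=O(t^{-1.497})$. For $\chi_tf$ only $k\ge at^{-3/8}$ occurs, and it contributes $O(a^{-7/2}t^{3/16})=O(t^{-1.559})$.

**The source terms.** We have $\int_0^{t}(|v|+H^2)\,\mathrm dt'\lesssim\log t$. So the times $t'\le t/2$ contribute $O(t^{-3/2}\log t)$ for $f$, and $O(t^{-2})$ for $\chi_tf$. The term with $H^2$ on $[t/2,t]$ is $O(t^{-2})$ in both cases. This proves (4.5).

**Slow modes.** Use $|\tilde s|\le n+\sqrt n+b$ and the Cauchy–Schwarz inequality on $\{p\le2t^{-3/8}\}$. Together with (2.4) this gives
$$\varepsilon\big|\tilde S[(1-\chi_t)f]\big|\lesssim\varepsilon\big(\varrho+t^{-9/16}\sqrt\varrho+t^{-9/8}H\big)\lesssim t^{-2}+\sqrt\varepsilon\,t^{-25/16}.$$
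This proves (4.6).

**The stimulated term.** At time $t'$, a mode in the support of $\chi_t$ has momentum $p'\ge t^{-3/8}/\lambda$. For such a mode,
$$E(p')^{-3}\lesssim\min\{1,(\lambda t^{3/8})^{1.1}\}.$$
Changing variables from $p$ to $p'$, we obtain
$$\varepsilon|B[\chi_tf]|\lesssim\int_0^t\varepsilon\varrho(t')H(t')\,\lambda^3\min\{1,(\lambda t^{3/8})^{1.1}\}\,\mathrm dt' .$$
This contains the second bound in (4.7). For the first, use $\varepsilon\varrho H\lesssim(1+t')^{-3}$ and (3.2). Since $4.1\cdot0.499>2$, the integral is $O(t^{-2+1.1\cdot3/8})=O(t^{-1.58})$. ∎

### 4.3 The golden rule

Put $A=\mathrm e^{\mathrm it}Z$. By (1.3) and (2.4),
$$\dot x=v-\tfrac12\varepsilon m^2\operatorname{Re}\tilde S[E^{-1}]+O_0(h^2),\qquad \dot v=-x+O_0(h^2). \tag{4.8}$$
Consequently
$$|\dot A|+|\dot h|\le C_0\big(h^2+\varepsilon|\tilde S[E^{-1}]|\big). \tag{4.9}$$
For a function $g$ we write $g^*(t)=\sup_{[t/2,t]}|g|$. Lemma 4.1 gives
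$$|J[f]|\le C_0\|f\|Z^*. \tag{4.10}$$

**Lemma 4.3.** *There are real numbers $c_f,c_f',c_f''$, linear in $f$ and bounded by $C_0\|f\|$, with*
$$c_f=\frac{m^2p_*}{8\pi}f(p_*),$$
*such that the following holds. If $\|f\|\le1$, $t\ge2T_1$ and $1\le\ell\le t^{1/5}$, then both $J[f]$ and $J[\chi_tf]$ are equal to*
$$(c_fx+c_f'v)+\mathrm i(c_fv+c_f''x)+O_0\big(\ell^{-1/2}Z^*+\ell^{1/2}\dot A^*\big).$$

*Proof.* Let $K_f(\sigma)=\int fE^{-3}\mathrm e^{-2\mathrm iE\sigma}\,\mathrm d\mu$. This is the kernel $K_f^1$ for constant $a$, so it obeys the first bound of Lemma 4.1. We compare both quantities with
$$\frac{\mathrm im^2}4\int_0^\infty K_f(\sigma)\big(v(t)\cos\sigma+x(t)\sin\sigma\big)\,\mathrm d\sigma. \tag{4.11}$$
In all three integrals, the lags $\sigma=t-t'\ge\ell$ contribute $O_0(\ell^{-1/2}Z^*)$.

Let $\sigma\le\ell$. Since $0\le H\le4/t$ on $[t/2,t]$,
$$|\Theta-E\sigma|\le C_0E\sigma^2/t,\qquad |w_1(p/\lambda)-w_1(p)|\le C_0E^{-3}\sigma/t .$$
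Using $|\mathrm e^{\mathrm iy}-1|\le2|y|^{1/2}$, we get $|K^1_f(t,t-\sigma)-K_f(\sigma)|\le C_0\sigma t^{-1/2}$. Inserting $\chi_t$ changes the kernel by $O_0(t^{-9/8})$. These differences contribute $O_0(\ell^2t^{-1/2}Z^*)$, and $\ell^2t^{-1/2}\le\ell^{-1/2}$.

Finally,
$$v(t-\sigma)=v(t)\cos\sigma+x(t)\sin\sigma+O_0(\sigma\dot A^*),$$
and this error contributes $O_0(\ell^{1/2}\dot A^*)$.

It remains to evaluate (4.11). In the variable $w=2E$ we have $K_f(\sigma)=\int g(w)\mathrm e^{-\mathrm iw\sigma}\,\mathrm dw$, where $g=fp/(4\pi^2E^2)$ for $w>2m$ and $g=0$ otherwise. The function $g$ is continuous, and both $g$ and $K_f$ are integrable. By Fourier inversion, the coefficient of $x$ in the real part of (4.11) and that of $v$ in its imaginary part are both $\frac{m^2}4\cdot\frac\pi2\,g(1)=c_f$. ∎

In particular, $\frac12\varepsilon m^2c_{1/E}=\Gamma$. This is where the assumption $2m<M$ produces damping.

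## 5 Reheating

Put $\nu=1.55$. The next proof treats the memory by a supremum argument of Halanay type [11].

**Proposition 5.1.** *If $\varepsilon_0$ is small enough, there is a $T_2$ with $\max\{2/\varepsilon,4T_1\}\le T_2\lesssim1/\varepsilon$ and the following property. Suppose that, for some $F$ and $T'\le\infty$,*
$$t^{-2}+\varepsilon\sup_{\|f\|\le1}\big|\tilde S[f]-J[\chi_tf]\big|\le Ft^{-\nu}\qquad\text{on }[T_2/2,T'). \tag{5.1}$$
*Then*
$$|Z|+\sup_{\|f\|\le1}|\tilde S[f]|\lesssim\big(\varepsilon^{-0.55}+F/\varepsilon\big)\,t^{-\nu}\qquad\text{on }[T_2,T').$$

*Proof.* We shall choose $\ell\ge1$ in terms of $m$. Require $\varepsilon_0\ell\le1$ and put $T_2=\max\{8/\Gamma,4T_1,\ell^5\}$.

For $T_2\le t_3<T'$ let $X=\sup_{[T_2/4,t_3]}t^\nu|Z|$. By (4.9), (4.10) and (5.1), on $[T_2,t_3]$,
$$Z^*\le C_0Xt^{-\nu},\qquad \dot A^*\le C_0(\varepsilon X+F)t^{-\nu}.$$
Lemma 4.3 therefore turns (4.8) into
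$$\frac{\mathrm d}{\mathrm dt}\begin{pmatrix}x\\v\end{pmatrix}=\mathsf M\begin{pmatrix}x\\v\end{pmatrix}+O_0\big((\varepsilon\ell^{-1/2}X+F)t^{-\nu}\big),\qquad 
\mathsf M=\begin{pmatrix}-\Gamma&1-\frac12\varepsilon m^2c'_{1/E}\\-1&0\end{pmatrix}.$$
The constant in the error term does not depend on $\ell$.

The matrix $\mathsf M+\Gamma/2$ is traceless and $O_0(\varepsilon)$-close to the generator of rotations. So its square is a negative multiple of the identity, and $|\mathrm e^{t\mathsf M}|\le2\mathrm e^{-\Gamma t/2}$ for small $\varepsilon_0$.

For $T_2\le t'\le t$ we have $(t/t')^\nu\le\mathrm e^{\Gamma(t-t')/4}$. On $[T_2/4,T_2]$ we have $t^\nu|Z|\le T_2^{0.55}$. Variation of constants from $T_2$ now gives
$$X\le2T_2^{0.55}+\frac{C_0}\Gamma\big(\varepsilon\ell^{-1/2}X+F\big).$$
Since $\varepsilon/\Gamma$ depends only on $m$, we can choose $\ell$ so that the coefficient of $X$ on the right is at most $\frac12$. This proves the bound for $Z$. The bound for $\tilde S[f]$ follows from (4.10) and (5.1). ∎

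This fixes $\varepsilon_0$.

**Theorem 5.2 (Reheating).** *For every solution with sub-Planckian data, the energy of the scalaron passes to the quantum field, and the expansion approaches that of the Einstein–de Sitter universe. More precisely, there is an $a_\infty>0$ such that, as $t\to\infty$,*
$$\frac{|Z|^2}{h^2}=O(t^{-1.1}),\qquad \frac{\varepsilon\varrho}{H^2}=1+O(t^{-0.55}),\qquad R=O(t^{-1.55}),$$
$$a=a_\infty t^{2/3}\big(1+O(t^{-0.1})\big),\qquad H=\frac2{3t}\big(1+O(t^{-0.1})\big).$$
*Here and in the proof the constants may depend on the solution.*

*Proof.* By (4.6) and (4.7), hypothesis (5.1) holds with $T'=\infty$ and $F\lesssim1$. Hence
$$|Z|+\sup_{\|f\|\le1}|\tilde S[f]|=O(t^{-1.55}). \tag{5.2}$$
Together with (1.2) and $h\asymp1/t$, this gives the first three assertions.

**The particles come to rest.** Apply (4.3) to $\psi=E-m$ on $[T_2,t_1]$, and write $\lambda=a(t)/a(t_1)$. Since $|D^j\psi_t|\le C_0\lambda^2p^2$, both test functions on the right of (4.3) have norm $O(\lambda^2)$. Also $\tilde N[\psi_t]=O(\lambda^2)$ at $t=T_2$. By (5.2) and (3.2),
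$$\big|\tilde N[E-m](t_1)\big|\lesssim\lambda(T_2)^5+\int_{T_2}^{t_1}\lambda^5t^{-3.1}\,\mathrm dt\lesssim t_1^{-2.1}.$$
For $\psi=E$, the middle term on the right of (4.2) is $m^2H^2/(96\pi^2)$. So (1.2) becomes
$$\Big(1-\frac{\varepsilon m^2}{96\pi^2}\Big)H^2=\varepsilon m\tilde N[1]+O(t^{-2.1}). \tag{5.3}$$
In particular, $\tilde N[1]\asymp t^{-2}$ for large $t$.

**Their number freezes.** Equation (4.3) with $\psi=1$ gives $\frac{\mathrm d}{\mathrm dt}(a^3\tilde N[1])=O(a^3t^{-3.1})$. Therefore
$$\frac{\mathrm d}{\mathrm dt}\log\big(a^3\tilde N[1]\big)=O(t^{-1.1}).$$
So $a^3\tilde N[1]$ has a positive limit, which it approaches at the rate $t^{-0.1}$. By (5.3) the same is true of $\frac{\mathrm d}{\mathrm dt}a^{3/2}=\frac32a^{3/2}H$. An integration completes the proof. ∎

For comparison, without the quantum field $|Z|=h$ for all time, and $R$ keeps oscillating with an amplitude of order $1/t$.

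## 6 The kinetic limit

We now fix $m$ and $Q$ and let $\varepsilon$ be small in terms of both, so that (1.4) holds automatically. Put
$$T=\varepsilon^{-1/4},\qquad T_\varepsilon=\varepsilon^{-21/20},\qquad \mathcal E_0=a(T)^3h(T)^2 .$$
By Corollary 3.4, $\mathcal E_0\asymp1$. On $[T/2,T_\varepsilon]$ we have $\varepsilon/t\le t^{-1.55}$. So Corollary 3.4, Lemma 4.2, (4.9) and (4.10) give, on this interval,
$$a^3\lesssim t^2,\qquad |A|\lesssim t^{-1},\qquad |\dot A|+|\dot h|+\varepsilon\sup_{\|f\|\le1}|\tilde S[f]|\lesssim t^{-1.55}. \tag{6.1}$$

A *dyadic interval at scale $\tau$* is an interval $I\subset[\tau,2\tau]\cap[T,T_\varepsilon]$. On such an interval an integration by parts gives
$$\Big|\int_IG\,\mathrm e^{\mathrm ijt}\,\mathrm dt\Big|\le2\sup_I|G|+\tau\sup_I|\dot G|,\qquad j=\pm1,\pm2. \tag{6.2}$$

**Lemma 6.1.** *Let $I$ be a dyadic interval at scale $\tau$, and let $f(t,p)$ satisfy $\|f\|\lesssim1$ and $\|\partial_tf\|\lesssim1/\tau$ on $I$. Then both*
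$$\varepsilon\int_Ia^3x\operatorname{Re}\tilde S[f]\,\mathrm dt\qquad\text{and}\qquad\varepsilon\int_Ia^3v\operatorname{Im}\tilde S[f]\,\mathrm dt$$
*are equal to*
$$\frac\varepsilon2\int_Ic_f\,a^3|Z|^2\,\mathrm dt+O\big(\tau^{-0.04}+\varepsilon\tau^{0.9}\big).$$

*Proof.* Use (4.5), and Lemma 4.3 with $\ell=t^{1/5}$. By (6.1) their errors are $O(\tau^{-1.1})$, and they contribute $O(\varepsilon\tau^{0.9})$.

The products $x(c_fx+c'_fv)$ and $v(c_fv+c_f''x)$ differ from $\frac12c_f|Z|^2$ by terms of the form $\operatorname{Re}(cA^2\mathrm e^{-2\mathrm it})$, with $|c|+\tau|\dot c|\lesssim1$. By (6.2) these contribute $O(\varepsilon\tau^{0.45})$.

It remains to treat $B[f]$. We first show that
$$\Big|\int_{I'}\mathrm e^{\mathrm i(\pm t-2\theta)}\,\mathrm dt\Big|\lesssim\tau^{1/2} \tag{6.3}$$
for every $k$ and every interval $I'\subset I$. The derivative $\pm1-2E$ of the phase is monotone, because $H\ge0$. Where its modulus exceeds $\tau^{-1/2}$, van der Corput's first-derivative test [20, Chap. VIII] gives the bound.

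On the remaining interval, $\log(k/a)=\log p_*+O(\tau^{-1/2})$. By (3.2) and $h\gtrsim1/\tau$, this interval has length $O(\tau^{1/2})$. This proves (6.3).

Now let $y$ be $x$ or $v$. It is a linear combination of $A\mathrm e^{-\mathrm it}$ and $\bar A\mathrm e^{\mathrm it}$. By (6.1), the supremum and the total variation of $A(t)f(t,k/a(t))$ on $I$ are $O(\tau^{-0.55})$. Integrating by parts against (6.3) gives
$$\Big|\int_{I'}y\,f(t,k/a)\,\mathrm e^{-2\mathrm i\theta}\,\mathrm dt\Big|\lesssim\tau^{-0.05}.$$
Write $a^3B[f]$ as an integral over $k$ and carry out the $t$-integration first. This yields
$$\varepsilon\Big|\int_Ia^3yB[f]\,\mathrm dt\Big|\lesssim\tau^{-0.05}\int_0^{2\tau}\varepsilon a^3\varrho H\,\mathrm dt'\lesssim\tau^{-0.05}\log\tau,$$
since $\varepsilon a^3\varrho\le a^3h^2\lesssim1$ on the range of integration. ∎

**Theorem 6.2 (Boltzmann equations of reheating).** *Let $|D^j\psi|\le E$ for $0\le j\le5$. If $\varepsilon$ is small enough in terms of $m$ and $Q$, then*
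$$a^3|Z|^2=\mathcal E_0\,\mathrm e^{-\Gamma t}+O(\varepsilon^{1/200}), \tag{6.4}$$
$$\varepsilon a^3N[\psi]=2\mathcal E_0\int_0^t\Gamma\mathrm e^{-\Gamma t'}\,\psi\Big(p_*\frac{a(t')}{a(t)}\Big)\,\mathrm dt'+O(\varepsilon^{1/200}), \tag{6.5}$$
*uniformly in $\psi$ and in $t\in[T,\infty)$.*

Thus the scalaron behaves like dust with lifetime $1/\Gamma$. Each decay produces two particles of momentum $p_*$, which then redshift freely. The initial data enter the leading terms only through $\mathcal E_0$.

*Proof.* The errors of Lemma 6.1, summed over a dyadic decomposition of $[T,T_\varepsilon]$, are $O(T^{-0.04}+\varepsilon T_\varepsilon^{0.9})=O(\varepsilon^{0.01})$.

**The scalaron up to $T_\varepsilon$.** Let $\mathcal E_s=a^3|Z|^2$ and $q=2E-m^2/(2E)$. By (1.3),
$$\begin{aligned}
\dot{\mathcal E}_s={}&3a^3h(x^2-v^2)+3a^3x|Z|^2+2\varepsilon a^3xN[q]\\
&-4\varepsilon\kappa a^3H^2xv-\varepsilon m^2a^3x\operatorname{Re}\tilde S[E^{-1}].
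\end{aligned}$$
Up to constant factors, the first three terms are real parts of integrands as in (6.2), with
$$G=a^3hA^2,\qquad G=a^3|A|^2A,\qquad G=\varepsilon a^3N[q]A .$$
In each case (6.1) gives $|G|\lesssim t^{-1}$ and $|\dot G|\lesssim t^{-1.55}$. For the third we use
$$\frac{\mathrm d}{\mathrm dt}\big(\varepsilon a^3N[q]\big)=\varepsilon a^3H\big(m^2\operatorname{Re}\tilde S[qE^{-2}]-N[Dq]\big)=O(t^{-0.55}).$$
So these terms contribute $O(\tau^{-0.55})$ on a dyadic interval. The fourth term is $O(t^{-2})$, and Lemma 6.1 applies to the fifth. Hence
$$\mathcal E_s(t)-\mathcal E_s(T)+\Gamma\int_T^t\mathcal E_s\,\mathrm dt'=O(\varepsilon^{0.01}).$$

By Corollary 3.4,
$$\varepsilon a^3\varrho\lesssim\varepsilon^{0.49}\qquad\text{on }[0,T]. \tag{6.6}$$
So $\mathcal E_s(T)=\mathcal E_0+O(\varepsilon^{0.49})$ by (1.2). The difference $z=\mathcal E_s-\mathcal E_0\mathrm e^{-\Gamma t}$ thus satisfies $z+\Gamma\int_T^tz\,\mathrm dt'=O(\varepsilon^{0.01})$. Solving this linear equation gives
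$$|z|+\Big|\Gamma\int_T^tz\,\mathrm dt'\Big|\lesssim\varepsilon^{0.01}\qquad\text{on }[T,T_\varepsilon]. \tag{6.7}$$

**The particles up to $T_\varepsilon$.** Fix any $t_1\ge T$ and let $\mathcal N(t)=\varepsilon a^3\tilde N[\psi_t]$ for $t\le t_1$. By (4.2) and (6.1), replacing $\tilde N$ by $N$ changes $\mathcal N$ by $O(\varepsilon^{0.1})$ on $[T,T_\varepsilon]$. In particular $\mathcal N(T)=O(\varepsilon^{0.1})$, by (6.6).

In (4.3), the term with $H^2$ contributes $O(t^{-1.55})$ to $\dot{\mathcal N}$. To the other term we apply Lemma 6.1 with $f=\psi_tE^{-3}$, for which $\frac14\varepsilon m^2c_f=2\Gamma\psi_t(p_*)$. For $T\le t\le\min\{t_1,T_\varepsilon\}$ we get
$$\begin{aligned}
\mathcal N(t)&=2\Gamma\int_T^t\mathcal E_s\,\psi_{t'}(p_*)\,\mathrm dt'+O(\varepsilon^{0.01})\\
&=2\mathcal E_0\int_0^t\Gamma\mathrm e^{-\Gamma t'}\psi_{t'}(p_*)\,\mathrm dt'+O(\varepsilon^{0.009}).
\end{aligned}\tag{6.8}$$
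The second step is an integration by parts, using (6.7) and $|\partial_t\psi_t(p_*)|\lesssim H$. This proves (6.4) and (6.5) on $[T,T_\varepsilon]$.

**Later times.** Let $[T,T')$ be the maximal interval on which
$$m\mathcal E_0<a^3h^2<2\mathcal E_0 .$$
Wherever (6.4) and (6.5) hold on this interval, (1.2) gives
$$a^3h^2=\mathcal E_0\Big(\mathrm e^{-\Gamma t}+\int_0^t\Gamma\mathrm e^{-\Gamma t'}\,2E\Big(p_*\frac{a(t')}{a(t)}\Big)\mathrm dt'\Big)+O(\varepsilon^{1/200}). \tag{6.9}$$
The bracket lies in $[2m,1]$. So $T'>T_\varepsilon$ for small $\varepsilon$.

By (6.5) and (6.6), $\varepsilon a^3\varrho\lesssim\varepsilon t+\varepsilon^{1/200}$ for $t\le1/\varepsilon$. On $[1/\varepsilon,T')$ we have $\varepsilon a^3\varrho\lesssim1$ and $a^3\asymp t^2$. There, the second bound in (4.7) gives
$$\varepsilon|B[\chi_tf]|\lesssim t^{-2}\big(1+\log(\varepsilon t)\big)\lesssim\varepsilon^{0.45}t^{-1.55}.$$
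Together with (4.6), this is (5.1) with $F\lesssim\varepsilon^{0.45}$. Since $T_2\le T_\varepsilon$ for small $\varepsilon$, Proposition 5.1 yields
$$|Z|+\sup_{\|f\|\le1}|\tilde S[f]|\lesssim t^{-1}(\varepsilon t)^{-0.55}\qquad\text{on }[T_\varepsilon,T').$$

Hence $\mathcal E_s\lesssim(\varepsilon t)^{-1.1}$, which extends (6.4) to $[T,T')$. By (4.3), $|\dot{\mathcal N}|\lesssim\varepsilon(\varepsilon t)^{-1.1}$. The total change of $\mathcal N$ after $T_\varepsilon$ is therefore $O((\varepsilon T_\varepsilon)^{-0.1})=O(\varepsilon^{1/200})$.

In this range, replacing $\tilde N$ by $N$ costs $O(\varepsilon)$. The part of the integral in (6.5) beyond $T_\varepsilon$ is exponentially small. So (6.8) extends (6.5) to $[T,T')$.

Now (6.9) holds on all of $[T,T')$, and it keeps $a^3h^2$ away from both $m\mathcal E_0$ and $2\mathcal E_0$. Thus $T'=\infty$. ∎

**Remark 6.3.** For light fields the theorem contains a radiation era. Let $t=\sigma/\Gamma$ with $\sigma\ge2$ fixed. In (6.5) with $\psi$ proportional to $E$, keep only $1\le\Gamma t'\le2$. There $a(t')/a(t)\ge(1-o(1))\sigma^{-0.667}$ by Corollary 3.4. Since $\varrho-3P\le mN[1]$, we obtain
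$$\limsup_{\varepsilon\to0}\frac{|Z|^2}{\varepsilon\varrho}\le\frac{3\sigma^{0.667}\mathrm e^{-\sigma}}{p_*},\qquad 
\limsup_{\varepsilon\to0}\frac{\varrho-3P}{\varrho}\le\frac{5m\,\sigma^{0.667}}{p_*}.$$
For $m\ll M$ both are small over a long range of $\sigma$. Inflation is then followed by eras dominated, in turn, by the scalaron, by radiation and by matter.

## 7 Outlook

For a conformally coupled field with $2m<M$, the passage from inflation to a classical Friedmann universe follows from the semiclassical Einstein equation, for all sub-Planckian expanding data. The threshold $\varepsilon_0$ was not computed, and the exponents were not optimized.

Three restrictions remain. First, the field is free, so reheating means here the transfer of energy to particles. Their spectrum (6.5) is not thermal, and thermalization would require interactions.

Second, for non-conformal coupling the highest derivative enters the equation nonlocally [12], and the positivity behind (1.2) is lost. One expects that runaway solutions must then be excluded before a statement like Theorem 5.2 can hold.

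Third, only homogeneous and isotropic solutions were considered. In view of the linear instabilities found in [7], inhomogeneous perturbations need a separate analysis.
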